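# Global convergence of the volume preserving fractional mean curvature flow, and a fractional Michael–Simon inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\ge2$ and $1-\frac1n<s<1$. We prove that every flat solution of the volume preserving $s$-fractional mean curvature flow, starting from an arbitrary bounded set of finite $s$-perimeter, becomes a Lipschitz graph over a sphere in finite time and converges exponentially to a single ball. The main tool is a bound on the classical perimeter in terms of the total fractional curvature. It yields the geometric fractional Michael–Simon inequality for all smooth bounded sets in the same range of $s$. That inequality is known to fail for $s<1-\frac1n$.

## 1. Introduction

Let $n\ge 2$, $0<s<1$ and $K(z)=|z|^{-n-s}$. The fractional perimeter and the fractional mean curvature [CRS] are
$$P_s(E)=\int_E\int_{E^c}K(x-y)\,dy\,dx,\qquad H_E(x)=\mathrm{p.v.}\int(\chi_{E^c}-\chi_E)(y)K(x-y)\,dy .$$
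We write $P$ for the classical perimeter, $B$ for the unit ball, and $m=|B|$. The volume preserving fractional mean curvature flow has normal velocity $\lambda(t)-H_{E(t)}$, where $\lambda(t)$ keeps the volume fixed.

Solutions are not expected to stay smooth, so we use the minimizing movement scheme of [DKK]. Let $d_E$ be the signed distance from $E$, negative inside. For $h>0$ put
$$r_h=h^{1/(1+s)},\qquad \mathcal E(F)=P_s(F)+r_h^{-s}\big||F|-m\big| .$$
A *discrete flow* from $E_0$ is any sequence with
$$E_k\in\operatorname{argmin}_F\Big\{\mathcal E(F)+\frac1h\int_Fd_{E_{k-1}}\Big\},\qquad k\ge1 .$$
A *flat flow* is an $L^1$ limit $E(t)$ of $E_{\lfloor t/h\rfloor}$ along a sequence $h\to0$; see [DKK, Appendix A].

### Previous results

Cesaroni and Novaga [CN] proved exponential convergence to a ball for nearly spherical $C^{1,1}$ data. Julin and La Manna [JL] proved it for convex data, completing work of Cinti, Sinestrari and Valdinoci [CSV].

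For general data, De Gennaro, Kubin and Kubin [DKK] proved smooth exponential convergence of the discrete flow with *fixed* $h$, when $n=2$, or when $n\le7$ and $s$ is close to $1$. Their result is not uniform in $h$, so it does not cover flat flows. As noted in [CN], the restriction on $n$ reflects the lack of an Alexandrov theorem for nonsmooth sets.

For the classical flow, exponential convergence of flat flows to unions of balls has been obtained in dimensions two and three [JMPS, JMOS]; see also [JN]. To our knowledge it is open for $n\ge4$.

Cabré, Cozzi and Csató [CCC] proved a fractional Michael–Simon inequality for convex sets and left the general case open. Julin and Palatucci [JP] showed that its geometric form, (1.2) below, is false for $s<1-\frac1n$.

### New results

Throughout, $E_0\subset B_{R_0}$, $|E_0|=m$ and $P_s(E_0)\le M_0$.

**Theorem A.** *Let $1-\frac1n<s<1$. There are $c,C,T,h_0>0$, depending only on $n,s,R_0,M_0$, with the following property. For every discrete flow with $h\le h_0$ there is $b\in\mathbb R^n$ such that, for $kh\ge T$,*
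$$E_k=\{b+r\theta:\ |\theta|=1,\ 0\le r<1+w_k(\theta)\},\qquad \|w_k\|_{W^{1,\infty}(\partial B)}\le Ce^{-c(kh-T)}. \tag{1.1}$$
*Consequently every flat flow satisfies (1.1) for $t>T$, with $t$ in place of $kh$ and a fixed centre $b$.*

No regularity, connectedness or smallness is assumed.

**Theorem B.** *Let $1-\frac1n<s<1$. Every bounded open set with $C^2$ boundary satisfies*
$$P(E)^{\frac{n-1-s}{n-1}}\le C(n,s)\int_{\partial E}|H_E|\,d\mathcal H^{n-1}. \tag{1.2}$$

By [JP], this range of $s$ is optimal, except possibly for the endpoint.

**Theorem C.** *For every $n\ge2$ and $s\in(0,1)$, the conclusion (1.1) holds for discrete flows if $T$ is allowed to depend on $h$. If $M_0\le P_s(B)+\varepsilon_0$, for a suitable $\varepsilon_0(n,s,R_0)>0$, then all of Theorem A holds.*

We do not prove eventual smoothness. We also leave open the large-data problem for flat flows when $s\le1-\frac1n$, and the version of (1.2) with a nonconstant test function.

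### Method

Energy dissipation provides times at which $\|H-\lambda\|_{L^2}$ is small. Continuous Steiner symmetrization [Br], used as in [CHVY], gives rigidity when $\|H-\lambda\|_{L^1}$ is small. Passing from $L^2$ to $L^1$ requires a bound on $P$, which the energy $P_s$ does not control.

Section 2 proves this bound by treating three kinds of dyadic cubes.

- On nearly flat cubes we linearize, in the spirit of De Giorgi and Allard.
- On cubes of bounded energy we use the theory of stationary sets of Millot, Sire and Wang [MSW].
- On cubes of large energy the limiting stress tensor satisfies a Cordes condition, which prevents concentration. Compare [GRS].

Sections 3–5 apply to all $s$. They use reflection, as in [FK, KK], and a two-point argument inspired by Cameron [Ca].

## 2. The perimeter estimate

In this section $1-\frac1n<s<1$. This condition allows us to fix
$$\frac1s<\gamma<\min\Big\{2,\frac{n-1}{n-1-s}\Big\}.$$

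**Proposition 2.1.** *Let $E$ be bounded with finite perimeter. Suppose that its first variation is*
$$\delta P_s(E)[X]=\int_{\partial^*E}(\lambda-V)X\cdot\nu\,d\mathcal H^{n-1},\qquad X\in C^1_c(\mathbb R^n;\mathbb R^n), \tag{2.1}$$
*with $\lambda\in\mathbb R$ and $f:=\int_{\partial^*E}|V|<\infty$. Then*
$$P(E)\le C(n,s,\gamma)\big[(1+|\lambda|)^\gamma|E|+P_s(E)^\gamma+f+f^\gamma\big].$$

### 2.1. Stationary phases

A *phase* in an open set $\Omega$ is a function $u:\mathbb R^n\to[0,1]$ that is a characteristic function in $\Omega$ and satisfies
$$p_u(x):=\tfrac12\int|u(x)-u(y)|K(x-y)\,dy\in L^1_{\rm loc}(\Omega).$$
For $X\in C_c^1(\Omega;\mathbb R^n)$, and with $z=x-y$, its first variation is
$$\delta P_s(u)[X]=\tfrac12\iint|u(x)-u(y)|\big[K(z)(\operatorname{div}X(x)+\operatorname{div}X(y))+\nabla K(z)\cdot(X(x)-X(y))\big]. \tag{2.2}$$
The phase is *stationary* if this always vanishes. Its *interface* is the set of points of $\Omega$ near which $u$ is not a.e. constant.

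Phases *converge* if they converge weakly-$*$ in $L^\infty(\mathbb R^n)$ and strongly in $W^{s,1}_{\rm loc}(\Omega)$, or equivalently in $H^{s/2}_{\rm loc}(\Omega)$. Then $p_u$ converges in $L^1_{\rm loc}(\Omega)$, and (2.2) passes to the limit.

Let $U$ be the Caffarelli–Silvestre extension of $u$, and let $\vartheta_u(x,r)=r^{s-n}\int_{B_r^+(x)}t^{1-s}|\nabla U|^2$. We use the following facts about stationary phases [MSW, Section 6].

**(S1)** $\vartheta_u(x,r)$ is nondecreasing in $r$ while $B_r(x)\Subset\Omega$. If $\Omega=\mathbb R^n$ and it is constant, then $u$ is a cone with vertex $x$. By monotonicity and the trace inequalities, a bound on $\int_\Omega p_u$ bounds $r^{s-n}\int_{B_r(x)}p_u$ for all balls in a compact subset of $\Omega$.

**(S2)** A sequence with $p_u$ bounded in $L^1_{\rm loc}(\Omega)$ has a subsequence converging to a stationary phase. The quantities $\vartheta$ converge, and the interfaces converge locally in Hausdorff distance.

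**(S3)** Outside a set of dimension at most $n-2$, every interface point has a half-space as a blow-up. This follows from (S1) and (S2) by Federer's dimension reduction.

### 2.2. Quantities attached to cubes

Cubes $Q$ are dyadic, with side $\ell\le1$ and centre $x_Q$. The side of $Q'$ is $\ell'$, and $aQ$ is the concentric open cube of side $a\ell$. We write $\mathcal D_j(Q)$ for the subcubes of generation $j$. A *flat set* $L$ is a half-space, $\emptyset$ or $\mathbb R^n$. Put $\sigma=(1-s)/2$ and
$$v(Q)=\ell^{-n}\min\Big\{\int_{3Q}u,\int_{3Q}(1-u)\Big\},\qquad \beta(Q)=\min_L\int\frac{\ell^s\,|u-\chi_L|\,dx}{(\ell+|x-x_Q|)^{n+s}},$$
$$W(Q)=\min\{v(Q),\beta(Q)\},\qquad S(Q)=\sum_{Q'\subset3Q,\ \ell'\le\ell}(\ell'/\ell)^{n-1+\sigma}W(Q'),$$
$$\Theta(Q)=\ell^{s-n}\int_{3Q}p_u,\qquad \mathcal F(Q)=\ell^{1+s-n}\sup\big\{|\delta P_s(u)[X]|:X\in C_c^1(3Q),\ |X|+\ell|\nabla X|\le1\big\}.$$
These quantities are scale invariant, so in the lemmas below we take $\ell=1$. Clearly
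$$\min_L\int_{3Q'}|u-\chi_L|\le CW(Q')\ell'^n. \tag{2.3}$$
Also $W(Q')\le C_{\ell'}W(Q)$ if $3Q'\subset3Q$, and $W$ is continuous under convergence of phases.

**Lemma 2.2.** *Let $D_A(z)=\int_A|u(x+z)-u(x)|\,dx$.*

*(a) Suppose $0<|z|\le r\le\frac18$ and $A+B_r\subset3Q$. Choose $z^*=2^iz$ with $r/2<|z^*|\le r$. Then*
$$D_A(z)\le C_r\big(|z|D_{A+B_r}(z^*)+|z|^{1-\sigma}S(Q)\big).$$

*(b) For $u=\chi_E$ we have $P(E)\le C|E|+C\sum_{Q'}W(Q')\ell'^{n-1}$.*

*(c) If $\int_{3Q'}u<\ell'^n/2$, then $\int_{Q'}u\le CW(Q')\ell'^n$. The same holds for $1-u$.*

*Proof.* The function
$$N_z(x)=|u(x+z)-u(x)|+|u(x+2z)-u(x+z)|-|u(x+2z)-u(x)|$$
vanishes for flat sets. By (2.3), $\int_{Q'}N_z\le CW(Q')\ell'^n$ when $2|z|\le\ell'<4|z|$. With $A'=A\cup(A-z)$ we have
$$2D_A(z)\le D_{A'}(2z)+\int_{A'}N_z .$$
Iteration gives (a). With $A=\mathbb R^n$ it bounds $D_A(z)/|z|$ by the right side of (b), which proves (b).

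In (c), the minimizer $L$ in (2.3) has $|L\cap3Q'|<\ell'^n$, so it misses $Q'$. ∎

### 2.3. Nearly flat cubes

**Lemma 2.3.** *There is $J=J(n,s)\ge1$ such that for every $\varepsilon>0$ there are $\delta,C_\varepsilon>0$ with the following property. If $u$ is a phase in $3Q$ and $W(Q)\le\delta$, then*
$$\max_{\mathcal D_J(Q)}W+2^{-J(n-1)}\sum_{\mathcal D_J(Q)}W\le\tfrac14W(Q)+\varepsilon S(Q)+C_\varepsilon\mathcal F(Q).$$

*Proof.* Suppose this fails for given $J$ and $\varepsilon$. The left side is at most $C_JW(Q)$. So there are counterexamples $u_j$ with
$$0<\varepsilon_j:=W_j(Q)\to0,\qquad S_j(Q)=O(\varepsilon_j),\qquad\mathcal F_j(Q)=o(\varepsilon_j).$$
We show that along a subsequence the left side is at most $(C_02^{-Js}+o(1))\varepsilon_j$. Here $C_0$ denotes constants depending only on $n,s$. This is a contradiction once $J$ is large.

*Step 1: away from a hyperplane.* Let $L_j$ be a flat set realizing $W_j(Q)$; it is $\emptyset$ or $\mathbb R^n$ if $W_j(Q)=v_j(Q)$. We may assume that $L_j$ converges. Let $\Pi$ be the boundary of the limit, possibly empty.

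Fix a compact $A\subset3Q\setminus\Pi$ and a small $\ell'$. For large $j$, Lemma 2.2(c) gives $\int_A|u_j-\chi_{L_j}|\le C\ell'^{1-\sigma}S_j(Q)$. Since $\ell'$ is arbitrary,
$$\int_A|u_j-\chi_{L_j}|=o(\varepsilon_j). \tag{2.4}$$
Thus $W_j(Q')=o(\varepsilon_j)$ for each $Q'\in\mathcal D_J(Q)$ with $\overline{3Q'}\cap\Pi=\emptyset$.

At most $C_02^{J(n-1)}$ cubes remain. Fix one of them, $Q_0$, and $x_0\in\overline{3Q_0}\cap\Pi$. Choose rigid coordinates $x=(x',x_n)$, with origins tending to $x_0$, in which $L_j=L:=\{x_n<0\}$. Then $B_{1/3}\Subset3Q$. From now on $\Pi=\{x_n=0\}$, and $B'_r=B_r\cap\Pi$.

The functions $w_j=(u_j-\chi_L)/\varepsilon_j$ satisfy $\int|w_j|(1+|x|)^{-n-s}\le C_0$. Along a subsequence, $w_j\chi_{B_{1/4}}dx\rightharpoonup\mu$. By (2.4), $\mu$ is supported on $\Pi$, and its mass is at most $C_0$. Also $K*(w_j\chi_{B_{1/4}^c})\to\psi$ smoothly in $B_{1/5}$, with bounds depending only on $n,s$.

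*Step 2: the linear equation.* Take $X=\phi(x')\zeta(x_n)e_n$, where $\phi\in C_c^\infty(B'_{1/8})$, $\zeta\in C_c^\infty(-\frac18,\frac18)$ and $\zeta=1$ on $[-\frac1{16},\frac1{16}]$. Using a smooth radial cutoff at a small scale $\tau$, split $K=k_0+k_1$ with $k_0$ supported in $B_\tau$ and $k_1$ smooth.

By Lemma 2.2(a), $D_A(z)\le C\varepsilon_j|z|^{1-\sigma}$ for small $z$ in two cases:

- $A=B_{1/4}$ and $z_n=0$;
- $A=B_{1/4}\cap\{|x_n|>\frac1{32}\}$ and $z$ is arbitrary.

On $\{|x_n|,|y_n|<\frac1{16}\}$, the bracket in (2.2) for $k_0$ equals $(\phi(x')-\phi(y'))\partial_nk_0(x-y)$. It changes sign when $x_n$ and $y_n$ are exchanged. Under this exchange, $|u_j(x)-u_j(y)|$ changes by at most
$$|u_j(x',x_n)-u_j(y',x_n)|+|u_j(x',y_n)-u_j(y',y_n)|.$$
We use the first case in this region and the second case elsewhere. The contribution of $k_0$ to (2.2) is then at most
$$C\varepsilon_j\int_{B_\tau}|z|^{1-\sigma-n-s}dz=C\varepsilon_j\tau^\sigma .$$

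The contribution of $k_1$ is $\int u_j\operatorname{div}(X\,k_1*(1-2u_j))$. On $\Pi$, the function $g=k_1*(1-2\chi_L)$ satisfies $g=0$ and $\partial_ng=2\int_\Pi k_1$. After division by $\varepsilon_j$, this contribution equals
$$\int w_j\operatorname{div}(gX)-2\int u_j\operatorname{div}(X\,k_1*w_j),$$
which converges to
$$2\int\!\!\int_\Pi(\phi(y)-\phi(x))k_1(x-y)\,dx\,d\mu(y)-2\int_\Pi\phi\psi .$$
Recall that $\mathcal F_j(Q)=o(\varepsilon_j)$, and let $\tau\to0$. We obtain $(-\Delta)^{(1+s)/2}\mu=c\psi$ in distributions on $B'_{1/8}$. By interior regularity, $\mu=w\,dx'$ on $B'_{1/10}$, with $\|w\|_{C^2}\le C_0$.

*Step 3: strong convergence.* We claim that
$$\int_{B_{1/12}}|u_j-\chi_{\{x_n<\varepsilon_jw(x')\}}|=o(\varepsilon_j). \tag{2.5}$$
Fix a small dyadic $\ell'$. Cover $B'_{1/12}$ by nonoverlapping $(n-1)$-cubes $I\subset B'_{1/10}$ of side $\ell'/n$. Each box $I\times(-\ell'/n,\ell'/n)$ lies in the triple of a dyadic cube of side $\ell'$, and each such cube is used boundedly many times.

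By (2.3), $u_j$ agrees on each box with a flat set, with total $L^1$ error at most $C\ell'^{1-\sigma}\varepsilon_j$. Since $u_j$ is $O(\varepsilon_j)$-close to $\chi_L$, these flat sets have the form $\{x_n<\varepsilon_ja_j(x')\}$. Here $a_j$ is affine on each $I$ and bounded in $j$.

Let $a_j\to a$ along a subsequence. Weak convergence gives $\|w-a\|_{L^1}\le C\ell'^{1-\sigma}$. Together with (2.4), this bounds the left side of (2.5) by $(C\ell'^{1-\sigma}+o(1))\varepsilon_j$, and the claim follows.

Finally, test $\beta_j(Q_0)$ with the half-space $\{x_n<\varepsilon_j(w(0)+\nabla w(0)\cdot x')\}$. Using (2.5) in $B_{1/12}$ and the weighted bound on $w_j$ outside it, we get
$$\limsup_j\frac{\beta_j(Q_0)}{\varepsilon_j}\le C_02^{-Js}\Big(1+\int_{B'_1}|x'|^{2-n-s}dx'+\int_{\Pi}(1+|x'|)^{1-n-s}dx'\Big).$$
Both integrals are finite. ∎

### 2.4. Cubes of large energy

**Lemma 2.4.** *There are $J_1,M_1,c_1>0$ such that, if $\Theta(Q)\ge M_1$ and $\mathcal F(Q)\le c_1\Theta(Q)$, then*
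$$2^{-J_1(n-1)}\sum_{\mathcal D_{J_1}(Q)}(1+\Theta)^\gamma\le\tfrac12\Theta(Q)^\gamma .$$

*Proof.* Consider phases $u_j$ with $\Theta_j:=\Theta_j(Q)\to\infty$ and $\mathcal F_j(Q)=o(\Theta_j)$. With $\hat z=z/|z|$, put
$$\mathsf T_j(x)=\tfrac12\int|u_j(x)-u_j(x-z)|K(z)\,[2I-(n+s)\hat z\otimes\hat z]\,dz .$$
Then $|\mathsf T_j|\le Cp_{u_j}$ and $\operatorname{tr}\mathsf T_j=(n-s)p_{u_j}$. Since $\int\min(|z|,1)K(z)\,dz<\infty$, for smooth $X$ we have
$$\delta P_s(u_j)[X]=\int\mathsf T_j:\nabla X+O(1).$$
Along a subsequence, $p_{u_j}/\Theta_j\rightharpoonup\mu$ and $\mathsf T_j/\Theta_j\rightharpoonup\mathsf T$ as measures in $3Q$. We have $\mu(3Q)\le1$ and $\operatorname{div}\mathsf T=0$.

Let $|e|=1$. Differentiate the identity $\iint|w(x)-w(y)|^2K=c\int|\xi|^s|\hat w|^2$ along the linear changes of variable $I+te\otimes e$. This gives
$$\iint|w(x)-w(y)|^2K(z)\,[2-(n+s)(\hat z\cdot e)^2]=c\int|\xi|^s\Big(1-s\frac{(\xi\cdot e)^2}{|\xi|^2}\Big)|\hat w|^2\le\iint|w(x)-w(y)|^2K .$$
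Apply this to $w=\zeta u_j$ with $\zeta\in C_c^\infty(3Q)$. The cutoff produces errors of size $O(1)$, so $\mathsf T\le\mu I$. Hence $\mathsf T=(I-sA)\mu$ with $A\ge0$ and $\operatorname{tr}A=1$. Since
$$(n-s)^2-(n-1)(n-2s+s^2)=(1-s)(n+(n-2)s)>0,$$
there is $\theta<1$ such that, in the Frobenius norm,
$$\sqrt{n-1}\,|\mathsf T|\le\theta\operatorname{tr}\mathsf T. \tag{2.6}$$

We claim that $\|\mu\|_{L^2(A_0)}\le C(n,s)$ on a neighbourhood $A_0$ of $\overline{2Q}$. Mollification preserves (2.6), so we may assume $\mathsf T$ is smooth. Take a cutoff $0\le\eta\in C_c^\infty(3Q)$ equal to $1$ on $A_0$.

Every complex matrix satisfies $|\operatorname{tr}N|\le|Ne|+\sqrt{n-1}|N|$. Apply this to the Fourier transform of $\eta^n\mathsf T$, with $e=\xi/|\xi|$. We bound the term $|Ne|$ by the mass when $|\xi|\le1$, and by the Hausdorff–Young inequality when $|\xi|\ge1$. With $\frac1q=\frac12+\frac1{2n}$, Plancherel's theorem and (2.6) give
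$$(1-\theta)(n-s)\|\eta^n\mu\|_2\le C+C\|\mathsf T\nabla(\eta^n)\|_q\le C+C\|\eta^n\mu\|_2^{1-1/n}.$$
This proves the claim.

Since $\gamma<2$, Hölder's inequality now gives, for $\ell'=2^{-J_1}$,
$$\limsup_j\Theta_j^{-\gamma}\sum_{Q'}\ell'^{n-1}(1+\Theta_j(Q'))^\gamma\le\sum_{Q'}\ell'^{n-1}\big(\ell'^{s-n}\mu(\overline{3Q'})\big)^\gamma\le C\ell'^{s\gamma-1}.$$
As $s\gamma>1$, we can fix $J_1$ so that this is less than $\frac12$. The lemma follows by contradiction. ∎

### 2.5. Cubes of bounded energy

Let $\mathcal X_M$ be the set of stationary phases in $3Q$ with $\Theta(Q)\le M$. It is compact by (S2). By (S1), its elements satisfy $\Theta(Q')\le C(M)$ for $Q'\subset2Q$ with $\ell'\le\frac14$.

Call a point *regular* if $W(Q')\to0$ as $\ell'\to0$, uniformly for $Q'$ in a neighbourhood of the point. Finer results on exactly stationary sets appear in [WWW] and [IF]. We need only the following.

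**Lemma 2.5.** *For all $M,\delta>0$ there is $\delta'>0$ such that, if $u\in\mathcal X_M$ and $W(Q)\le\delta'$, then:*

*(a) $W(Q')\le\delta$ for all $Q'\subset Q$, and for all $Q'\subset2Q$ with $\ell'\le\frac14$;*

*(b) every point of $\overline Q$ is regular.*

*For every $u\in\mathcal X_M$, the nonregular points of $\overline Q$ form a compact $\mathcal H^{n-1}$-null set.*

*Proof.* (a) Otherwise there are $u_j\to u$ in $\mathcal X_M$ with $W_j(Q)\to0$, and cubes $Q_j$ with $W_j(Q_j)>\delta$. Their sides $\ell_j$ tend to $0$, and $3Q_j$ contains an interface point $x_j$. By (S2), $u$ is not constant in $3Q$. As $W_u(Q)=0$, it is a half-space.

Let $\vartheta_0$ be the value of $\vartheta$ at a boundary point of a half-space. By (S1) and (S2), a subsequence of $u_j(x_j+\ell_j\,\cdot)$ converges to a nonconstant stationary phase $\tilde u$ in $\mathbb R^n$, with $\vartheta_{\tilde u}(0,r)\le\vartheta_0$ for all $r$.

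The interface of $\tilde u$ has positive $\mathcal H^{n-1}$ measure. By (S3) it contains a point $y$ with a half-space blow-up. Then
$$\vartheta_0\le\vartheta_{\tilde u}(y,r)\le(1+|y|/r)^{n-s}\vartheta_0 .$$
By (S1), $\tilde u$ is a cone with vertex $y$, hence a half-space. So $\beta_j(Q_j)\to0$, a contradiction.

(b) We may decrease $\delta$. Given $i$, if $\delta$ is small, then (S2) shows the following for each $Q'\subset 2Q$ with $\ell'\le\frac14$: at most $C(n)2^{i(n-1)}$ cubes of $\mathcal D_i(Q')$ have triples meeting the interface. Only such cubes have $W\neq0$. Choose $i$ with $C(n)\le2^{i\sigma/2}$ and iterate. This gives
$$S(Q')\le C\sup\{W(Q''):Q''\subset3Q',\ \ell''\le\ell'\}\qquad\text{if }3Q'\subset2Q,\ \ell'\le\tfrac14 .$$
For $k\ge5$ let
$$\omega_k=\sup\{W(Q'):\ell'\le2^{-k},\ Q'\subset(\tfrac32+2^{3-k})Q\}.$$
Apply Lemma 2.3, with $\varepsilon=1/(4C)$ and $\mathcal F=0$, to the $J$-th ancestors of the cubes in $\omega_{k+J}$. We get $\omega_{k+J}\le\frac12\omega_k$, which proves (b).

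Finally, apply (b) to small cubes. It shows that every point off the interface, or with a half-space blow-up, is regular. The last assertion then follows from (S3). ∎

**Lemma 2.6.** *Given $\delta>0$, there are $M\ge1$, $\delta_1>0$ and $J_2$ with the following property. Put*
$$Z(Q)=(1+\Theta(Q))^\gamma\ \text{ if }W(Q)>\delta_1\text{ or }\Theta(Q)>M,\qquad Z(Q)=0\ \text{ otherwise}.$$
*For every $\varepsilon>0$ there is $C_\varepsilon$ such that, with $Y=\varepsilon S+C_\varepsilon\mathcal F^\gamma$, the following hold for every set of finite $s$-perimeter.*

*(a) $Q$ has a partition into dyadic cubes $Q'$ of generations between $1$ and $J_2$ with*
$$\sum\ell'^{n-1}Z(Q')\le\tfrac12Z(Q)+Y(Q).$$

*(b) If $Z(Q)+Y(Q)<1$, then $W\le\delta$ on all subcubes of generations $0,\dots,J_2$.*

*Proof.* Let $M_*<\infty$ be the supremum of $\Theta(Q)$ over phases with $W(Q)=0$. Take $M>\max(1,M_1,M_*)$. Let $2\delta_1$ be the number $\delta'$ given by Lemma 2.5 for $M$ and $\delta/2$.

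Suppose $\Theta(Q)>M$. Then (b) is vacuous. If $\mathcal F\le c_1\Theta$, (a) is Lemma 2.4. Otherwise the partition $\mathcal D_1(Q)$ works, for large $C_\varepsilon$.

Next let $u\in\mathcal X_M$. Cover a neighbourhood in $\overline Q$ of its nonregular points by finitely many nonoverlapping dyadic subcubes with $\sum\ell'^{n-1}(1+\Theta(Q'))^\gamma<\frac12$. No cubes are needed if $W(Q)\le2\delta_1$. Divide the rest of $Q$ into very small cubes. These have $W<\delta_1$ by regularity, and $\Theta<M$ by (S2) and the choice of $M_*$.

This partition satisfies (a), without the term $Y$, for all phases near $u$. Compactness of $\mathcal X_M$ therefore gives $J_2\ge J_1$ and a neighbourhood $\mathcal U$ of $\mathcal X_M$ on which (a) holds. By Lemma 2.5(a), we can shrink $\mathcal U$ so that (b) holds there too. Neither $J_2$ nor $\mathcal U$ depends on $\varepsilon$.

Finally let $\Theta(Q)\le M$. If $Y(Q)$ exceeds a suitable constant $C(M)\ge1$, then $\mathcal D_1(Q)$ works and (b) is vacuous. Otherwise $S\le C(M)/\varepsilon$ and $\mathcal F^\gamma\le C(M)/C_\varepsilon$. By Lemma 2.2(a) and $1-\sigma>s$, such phases form a precompact family. As $C_\varepsilon\to\infty$ their limits lie in $\mathcal X_M$. So they belong to $\mathcal U$ when $C_\varepsilon$ is large. ∎

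### 2.6. Summation

*Proof of Proposition 2.1.* Let $u=\chi_E$. Poincaré's inequality gives
$$\sum_{\ell(Q)=\ell}v(Q)\ell^{n}\le C\min\{|E|,\ell P(E)\}. \tag{2.7}$$
By (2.1),
$$\mathcal F(Q)\le\ell^{1+s-n}\int_{3Q\cap\partial^*E}|V|+C|\lambda|\ell^sv(Q).$$
For $0<\kappa<\sigma/2$ write $\langle G\rangle=\sum_QG(Q)\ell^{n-1+\kappa}$. Then $\langle W\rangle<\infty$ by (2.7), and $\langle S\rangle\le C\langle W\rangle$. All constants below are independent of $\kappa$. Since $n-1>\gamma(n-1-s)$ and $s\gamma>1$, summing geometric series gives
$$\langle\mathcal F\rangle+\langle\mathcal F^\gamma\rangle\le C\big(f+f^\gamma+|\lambda||E|^sP(E)^{1-s}+|\lambda|^\gamma|E|\big)=:\Xi .$$

Sum Lemma 2.3 over the cubes with $W\le\delta$, and use the trivial bound $W\le C$ on the subcubes of the others. The first $J$ generations contribute at most $C|E|$. Fixing $\varepsilon$ small, and hence fixing $\delta$, we obtain
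$$\langle W\rangle\le C\big(|E|+\Xi+\langle\mathbf 1_{W>\delta}\rangle\big). \tag{2.8}$$

Now apply Lemma 2.6 with this $\delta$ and a new parameter $\varepsilon'$. Starting from the unit cubes and partitioning repeatedly, we obtain a tree $\mathcal T$. The sum of $Z$ over the unit cubes is at most $C(|E|+P_s(E)^\gamma)$. By Lemma 2.6(a),
$$\langle Z\mathbf 1_{\mathcal T}\rangle\le C(|E|+P_s(E)^\gamma)+2\langle Y\rangle .$$
Every cube lies at most $J_2$ generations below a cube of $\mathcal T$. So Lemma 2.6(b) gives
$$\langle\mathbf 1_{W>\delta}\rangle\le C\langle(Z+Y)\mathbf 1_{\mathcal T}\rangle\le C\big(|E|+P_s(E)^\gamma+\varepsilon'\langle W\rangle+C_{\varepsilon'}\Xi\big),$$
where $C$ does not depend on $\varepsilon'$.

Insert this in (2.8), choose $\varepsilon'$ small, and let $\kappa\to0$. By Lemma 2.2(b), $P(E)\le C(|E|+P_s(E)^\gamma+\Xi)$. Young's inequality absorbs the term containing $P(E)^{1-s}$, at the cost of $C|\lambda|^{1/s}|E|$. ∎

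*Proof of Theorem B.* Identity (2.1) holds with $\lambda=0$ and $V=-H_E$ [FFMMM, Theorem 6.1]. Rescale $E$ so that $P(E)=p_0$, a small constant. Then $|E|\le Cp_0^{n/(n-1)}$. The standard interpolation inequality
$$P_s(E)\le C|E|^{1-s}P(E)^s \tag{2.9}$$
gives $P_s(E)^\gamma\le Cp_0^\gamma$. For $p_0=p_0(n,s)$ small, Proposition 2.1 forces $f\ge c(n,s)$. Both sides of (1.2) are homogeneous of degree $n-1-s$, so (1.2) follows. ∎

## 3. The discrete flow

From now on $s\in(0,1)$ is arbitrary and $h$ is small. Write
$$d_k=d_{E_k},\qquad V_k=d_{k-1}/h,\qquad \mathcal E_k=\mathcal E(E_k).$$
Comparison with $E_{k-1}$ gives
$$\frac1h\int_{E_k\triangle E_{k-1}}|d_{k-1}|\le\mathcal E_{k-1}-\mathcal E_k. \tag{3.1}$$
In particular $P_s(E_k)\le M_0$ and $||E_k|-m|\le M_0r_h^s$. The fractional isoperimetric inequality gives $\mathcal E_k\ge P_s(B)$ for small $h$.

Minimizers exist and are bounded [DKK, Proposition 3.1]. Suppose $x$ lies in the support of $\chi_{E_k}$ and $d_{k-1}(x)\ge r_h$. The one-sided density estimate [DKK, Proposition 3.2] gives $|E_k\cap B_{r_h}(x)|\ge cr_h^n$. Comparison with $E_k\setminus B_{r_h}(x)$ then gives $d_{k-1}(x)\le C_1r_h$. The same argument applies to the complement, so
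$$\{d_{k-1}<-C_1r_h\}\subset E_k\subset\{d_{k-1}\le C_1r_h\}. \tag{3.2}$$
Consequently $F=r_h^{-1}E_k$ satisfies $P_s(F)\le P_s(G)+\Lambda|F\triangle G|$ whenever $\operatorname{diam}(F\triangle G)\le1$, with $\Lambda=\Lambda(n,s)$.

We use the standard theory of such almost minimizers ([CRS], [CG], [FFMMM, Section 3]).

- They satisfy two-sided density estimates at scales at most $1$.
- They form a compact family in $L^1_{\rm loc}$, with local Hausdorff convergence of the boundaries.
- Sufficiently flat boundaries are $C^{1,\alpha}$ graphs, with uniform bounds.
- The singular set is closed and $\mathcal H^{n-1}$-null. It contains no point touched by a ball from either side.

Since $d_{k-1}$ is Lipschitz, the regular part of $\partial E_k$ is $C^2$ [DKK, Proposition 3.1]. For $k\ge1$ we take $E_k$ to be the interior of the support of $\chi_{E_k}$.

**Lemma 3.1.** *For $k\ge1$ we have $P(E_k)\le CM_0r_h^{s-1}$ and $|\{|d_k|\le C_1r_h\}|\le CM_0r_h^s$. Moreover,*
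$$h\int_{\partial E_k}V_k^2\le C(\mathcal E_{k-1}-\mathcal E_k). \tag{3.3}$$

*Proof.* First we show that $\mathcal H^{n-1}(\partial E_k\cap B_r(x))\le Cr^{n-1}$ for $r\le r_h$. By compactness and the regularity facts above, $\partial E_k\cap B_r(x)$ has measure at most $Cr^{n-1}$ outside finitely many balls whose radii satisfy $\sum r_i^{n-1}\le\frac12r^{n-1}$. Iterating inside these balls gives the bound.

By the density estimates, each ball $B_{r_h}(x)$ with $x\in\partial E_k$ contributes at least $cr_h^{n-s}$ to $P_s(E_k)$. So $CM_0r_h^{s-n}$ such balls cover $\partial E_k$. This gives the first two assertions.

For (3.3), apply Vitali's lemma to the balls $B_r(x)$ with $x\in\partial E_k$ and $r=c|d_{k-1}(x)|>0$. By (3.2) we may choose $c<\frac1{10}$ so that $5r\le r_h$. Each such ball lies on one side of $\partial E_{k-1}$. Hence
$$\int_{\partial E_k\cap B_{5r}(x)}d_{k-1}^2\le Cr^{n+1}\le C\int_{(E_k\triangle E_{k-1})\cap B_r(x)}|d_{k-1}|.$$
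Sum over the disjoint balls and use (3.1). ∎

### Reflection

For an open half-space $L$, let $x\mapsto x^*$ be the reflection in $\partial L$. Call $E$ *$(b,\rho)$-reflective* if $(E\cap L)^*\subset E$, up to null sets, for every $L$ disjoint from $B_\rho(b)$. Reflecting nearest points shows that such a set satisfies
$$d_E(y)\le d_E(x)\quad\text{whenever}\quad|x-b|^2-|y-b|^2\ge2\rho|x-y|. \tag{3.4}$$
In particular,
$$x\in\overline E\ \Longrightarrow\ B_{|x-b|-2\rho}(b)\subset\overline E. \tag{3.5}$$
The *polarization* of $F$ is $F^L=(F\setminus A)\cup A^*$, where $A=\{x\in F\cap L:x^*\notin F\}$. It preserves volume. It does not increase $P_j(F):=\int_F\int_{F^c}j(x-y)$ for any radially nonincreasing kernel $j\ge0$. For $F=E_k$, minimality gives
$$0\le P_s(F)-P_s(F^L)\le\frac1h\int_A\big(d_{k-1}(x^*)-d_{k-1}(x)\big)dx. \tag{3.6}$$

**Lemma 3.2.** *Every $E_k$ is $(0,R_0)$-reflective and is contained in $B_R$, where $R=2R_0+2$. If $k\ge2$ and $E_{k-1}$ is $(b,\rho)$-reflective, then so is $E_k$.*

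*Proof.* Suppose $E_{k-1}$ is $(b,\rho)$-reflective, with $(b,\rho)=(0,R_0)$ if $k=1$. Let $L$ have positive distance from $B_\rho(b)$.

By (3.4), the integrand in (3.6) is nonpositive. If it vanishes at $x\in L$, then (3.4) shows that $x$ is a local minimum of $d_{k-1}$. Such points form a null set, because $|\nabla d_{k-1}|=1$ a.e. in $L$. Hence $|A|=0$. Tangent half-spaces follow by approximation.

The inclusion $E_k\subset B_R$ follows from (3.5) and the volume bound. ∎

Constants may now also depend on $R$.

**Lemma 3.3.** *For $k\ge1$ there is $\lambda_k\in\mathbb R$ such that, for uniformly bounded sets $G$,*
$$P_s(G)\ge P_s(E_k)+\int(\chi_G-\chi_{E_k})(\lambda_k-V_k)-o(|G\triangle E_k|). \tag{3.7}$$
*If $|E_k|\ne m$, then $\lambda_k=r_h^{-s}\operatorname{sign}(m-|E_k|)$. Identity (2.1) holds with $\lambda_k$ and $V_k$. At every boundary point $y$ touched by a ball,*
$$d_{k-1}(y)=h\big(\lambda_k-H_{E_k}(y)\big). \tag{3.8}$$
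*Finally, the negative part of $\lambda_k$ satisfies*
$$h\lambda_k^-\le C(\mathcal E_{k-1}-\mathcal E_k). \tag{3.9}$$

*Proof.* Let $F=E_k$. If $|F|\ne m$, then (3.7) is minimality.

Suppose $|F|=m$. By lower semicontinuity we need only consider $G\to F$ with $P_s(G)\to P_s(F)$. Compare $F$ with $(m/|G|)^{1/n}G$ and expand to first order. This gives (3.7) with
$$nm\lambda_k=(n-s)P_s(F)+\int_F\operatorname{div}(V_k\,x).$$
Applying (3.7) along the flow of a vector field, in both time directions, gives (2.1). Then (3.8) holds at all regular points.

For (3.9), let $G$ minimize $P_s$ among sets with $F\subset G\subset B_R$, and put $G_t=(1-t)G$. By submodularity and minimality,
$$P_s(F\cap G_t)\le P_s(F)+P_s(G_t)-P_s(G)\le P_s(F)-ct .$$
Apply (3.7) to $F\cap G_t$. Since $F\setminus G_t\subset F\setminus(1-t)F$, letting $t\to0$ gives
$$R\int_{\partial F}(\lambda_k-V_k)_+\ge c .$$
We also have $4\lambda_k^-(\lambda_k-V_k)_+\le V_k^2$ pointwise. So (3.9) follows from (3.3). ∎

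## 4. Two symmetrization arguments

Both arguments use the following observation. Let $F=E_k$ have barycentre $g$. Suppose that $|G|=|F|$, that $\operatorname{diam}G\le4R$, and that $P_j(G)\le P_j(F)$ for all radially nonincreasing $j\ge0$. Then
$$P_s(F)-P_s(G)\ge c_0\Big(\int_F|x-g|^2-\int_G|x-g|^2\Big),\qquad c_0=c_0(n,s,R)>0. \tag{4.1}$$
Indeed, $K-c(16R^2-|z|^2)_+$ is nonnegative and radially nonincreasing for small $c$. The quadratic kernel contributes $c\iint_{G\times G}|x-y|^2$ plus a function of the volume. This double integral is at most $2|G|\int_G|x-g|^2$, with equality when $G=F$.

### 4.1. An Alexandrov theorem without smoothness

**Lemma 4.1.** *For all $A,\varepsilon>0$ there is $\eta>0$, independent of $h$ and $k\ge1$, with the following property. If $|E_k|=m$, $P(E_k)\le A$ and $\int_{\partial E_k}|V_k|\le\eta$, then $P_s(E_k)\le P_s(B)+\varepsilon$.*

*Proof.* Put the origin at the barycentre of $F=E_k$, and fix a direction $e$. On almost every line parallel to $e$, the set $F$ is a finite union of intervals $I$ with disjoint closures. Let $c_I$ be the $e$-coordinate of the centre of $I$.

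Define $F_\tau$ by moving each interval rigidly with $\dot c_I=-c_I$, and merging intervals when they meet. This is continuous Steiner symmetrization [Br]. For an integrable radially nonincreasing kernel $j$, the interaction of two parallel intervals is a nonincreasing function of $|c_I-c_{I'}|$. Hence $P_j(F_\tau)\le P_j(F)$. This extends to general $j$ by monotone convergence.

On each line the second moment is nonincreasing, with initial derivative $-2\sum|I|c_I^2$. By (4.1) and Fatou's lemma,
$$\liminf_{\tau\to0}\frac{P_s(F)-P_s(F_\tau)}\tau\ge2c_0\int_{e^\perp}\sum_I|I|c_I^2 .$$
On each line, $F_\tau\triangle F$ lies within distance $2R\tau$ of the original endpoints. By (3.7), the left side is therefore at most $4R\int_{\partial F}|V_k|$.

Let $F^e$ be the Steiner symmetral of $F$ with respect to $e^\perp$. Since $\sum|I|^3\le(\sum|I|)^3$, we conclude that
$$0\le\int_F|x|^2-\int_{F^e}|x|^2\le\int_{e^\perp}\sum_I|I|c_I^2\le C\int_{\partial F}|V_k|. \tag{4.2}$$

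Now take a sequence of such sets with $\eta\to0$. A subsequence converges in $L^1$ to a set $G$. Steiner symmetrization is continuous in $L^1$, so (4.2) gives $G=G^e$ for every $e$. Thus $G=B$. The perimeter bound and (2.9), applied to symmetric differences, show that $P_s$ converges to $P_s(B)$. ∎

### 4.2. Exponential contraction

**Proposition 4.2.** *If $E_{k_0}$ is $(b_0,\frac18)$-reflective for some $k_0\ge1$, then (1.1) holds with $T=k_0h+C$.*

*Proof.* Suppose $k\ge2$ and $E_{k-1}$ is $(0,\rho)$-reflective, with $\rho\le\frac18$. By Lemma 3.2, so is $F=E_k$. Hence its barycentre satisfies $|g|\le\rho$, and $B_{1/2}\subset F\subset B_2$ by (3.5).

Let $L=\{x\cdot e>a\}$ with $|e|=1$ and $|a|\le\rho$, and let $A$ be as in (3.6). For $x\in A$ we have $|x^*|\ge\frac12$, so $|x|\ge\frac14$. Also $|x|^2-|x^*|^2=2a|x-x^*|$.

Move $x$ radially outwards by $t=8(\rho-a)|x-x^*|$, to a point $\tilde x$. Then
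$$|\tilde x|^2-|x^*|^2-2\rho|\tilde x-x^*|\ge-2(\rho-a)|x-x^*|+2t(|x|-\rho)\ge0 .$$
By (3.4), $d_{k-1}(x^*)\le d_{k-1}(\tilde x)\le d_{k-1}(x)+t$. Combining (3.6) with (4.1) gives
$$2c_0(a-g\cdot e)\int_A|x-x^*|\le\frac{8(\rho-a)}h\int_A|x-x^*| .$$
Put $q=c_0h/4$. It follows that $|A|=0$ whenever $a>(\rho+q\,g\cdot e)/(1+q)$. In other words,
$$E_k\ \text{ is }\ \Big(\frac{qg}{1+q},\frac\rho{1+q}\Big)\text{-reflective}.$$
The new ball is contained in the old one.

By induction, $E_k$ is reflective with respect to nested balls of radii $\rho_k=\frac18(1+q)^{k_0-k}$. Let $b$ be the common point of their closures. Then $E_k$ is $(b,2\rho_k)$-reflective, and (3.4) implies
$$\big||x-b|^2-|y-b|^2\big|\le4\rho_k|x-y|\qquad\text{for }x,y\in\partial E_k .$$
Together with (3.5), this shows that $\partial E_k$ is a radial graph about $b$ with Lipschitz constant at most $C\rho_k$, once $\rho_k$ is small.

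It remains to identify the radius. Let $\underline r_k$ and $\overline r_k$ be the inradius and circumradius of $E_k$. By (3.5), $\overline r_k-\underline r_k\le2\rho_k$. Apply (3.8) at the point of $\partial E_k$ farthest from the previous circumcentre, and at the point nearest to the previous incentre. This gives
$$\overline r_k\le\overline r_{k-1}+h\lambda_k,\qquad\underline r_k\ge\underline r_{k-1}+h\lambda_k-Ch. \tag{4.3}$$
If $\overline r_k>1+2\rho_k$, then $|E_k|>m$, so $h\lambda_k=-r_h$. Since $\rho_{k-1}-\rho_k\le Ch$ and $h=o(r_h)$, the quantity $(\overline r_k-1-2\rho_k)_+$ drops by at least $r_h/2$ per step until it vanishes, and then stays zero. The same holds for $(1-2\rho_k-\underline r_k)_+$. Both vanish within time $1$, and (1.1) follows. ∎

## 5. From small energy to reflectivity

A set with almost minimal energy may still have holes, distant components and many sheets. We show that these disappear in bounded time.

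**Proposition 5.1.** *There is $\varepsilon_0=\varepsilon_0(n,s,R)\in(0,1)$ with the following property for small $h$. If $k_0\ge1$ and $\mathcal E_{k_0}\le P_s(B)+\varepsilon_0$, then $E_k$ is $(b,\frac18)$-reflective for some $b$ and some $k\in[k_0,k_0+4/h]$.*

*Proof.* By (3.9),
$$h\sum_{k>k_0}\lambda_k^-\le C\varepsilon_0. \tag{5.1}$$
If a set $F$ has an interior ball of radius $\varrho$ at $y\in\partial F$, then for $0<t\le\varrho$,
$$H_F(y)\le C\frac{t^{1-s}}\varrho-ct^{-s}+2\int_{F^c\setminus B_t(y)}K(y-z)\,dz. \tag{5.2}$$
In particular $H_F(y)\le C\varrho^{-s}$. Let $x$ be the centre of the ball, and take for $t$ a small fixed multiple of $\varrho$. Then $K(y-z)\le CK(x-z)$ outside $B_t(y)$, so also
$$H_F(y)\le-\varrho^{-s}+Cp_{\chi_F}(x). \tag{5.3}$$

**Step 1: an interior ball of definite size.** Put
$$\varrho_k(x)=-d_k(x),\qquad q_k(x)=\lambda_k^-+Cp_{\chi_{E_k}}(x).$$
If $\varrho_{k-1}(x)>C_1r_h$, then $x\in E_k$ by (3.2). Let $y$ be a point of $\partial E_k$ nearest to $x$. Since $d_{k-1}(y)\le\varrho_k-\varrho_{k-1}$, equations (3.8) and (5.3) give
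$$\varrho_k\ge\varrho_{k-1}+h(\varrho_k^{-s}-q_k). \tag{5.4}$$

We have $h\sum\int_{B_R}q_k\le C$, where the sum is over $k_0<k\le k_0+2/h$. By Lemma 3.1, $|\{\varrho_k>C_1r_h\}|\ge m/2$ for every $k\ge1$. Apply the weak $(1,1)$ maximal inequality in the variable $k$, and integrate in $x$. This yields $N_0=N_0(n,s,R)\ge1$, an index $i\in[k_0,k_0+1/h]$ and a point $x$ with
$$\varrho_i(x)>C_1r_h,\qquad\sum_{i<k\le l}q_k(x)\le N_0(l-i)\quad\text{for }i<l\le i+1/h .$$
Let $r_0=(2N_0)^{-1/s}\le\frac12$. As long as $\varrho_l<r_0$, induction in (5.4) gives $\varrho_l\ge\varrho_i+N_0h(l-i)$. Hence $\underline r_{k_1}\ge r_0$ for some $k_1\le k_0+2/h$.

**Step 2: confinement to a thin annulus.** Fix a small $\delta=\delta(n,s)$, to be determined in Steps 3 and 4. We then choose $\theta$ large, $\varepsilon_0$ small and $h$ small, in this order.

By compactness and the equality case of the fractional isoperimetric inequality, each $E_k$ with $k\ge k_0$ is as close as we wish in $L^1$ to a ball $B_1(b_k)$.

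Let $y\in\partial E_k$, with outer normal $\nu$, have an interior ball of radius $r_0/4$. Given $N$, we claim that for small $\varepsilon_0$ and $h$,
$$\text{either }\ H_{E_k}(y)\le-N\quad\text{or}\quad|y-b_k-\nu|\le\delta .$$
To see this, pass to a limit along a sequence of counterexamples. The interior balls converge to a ball inside $B_1(b)$. If the limit of $y$ lies on $\partial B_1(b)$, then $\nu=y-b$ in the limit. Otherwise (5.2) shows that the curvatures tend to $-\infty$.

For an exterior ball the same alternative holds, with $H_{E_k}(y)\ge N$ in the first case. We take $\theta\delta\ge Cr_0^{-s}+1$ and $N$ large. Then
$$\theta(y-b_k)\cdot\nu-H_{E_k}(y)\ge\theta(1-2\delta)+1 \tag{5.5}$$
at points with an interior ball of radius $r_0/4$. At points where $E_k$ touches an enclosing sphere we have $H_{E_k}(y)\ge0$, and there
$$\theta(y-b_k)\cdot\nu-H_{E_k}(y)\le\theta(1+2\delta)-1. \tag{5.6}$$

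Suppose $\underline r_{k-1}\ge r_0/2$, and let $z$ be an incentre of $E_{k-1}$. Put $z'=z+\theta h(b_k-z)$, and let $y=z'+r'\nu$ be a point of $\partial E_k$ nearest to $z'$. By (3.2), $z'\in E_k$ and $r_0/4\le r'\le\underline r_k$. By (3.8),
$$h\big(\lambda_k-H_{E_k}(y)\big)\le|y-z|-\underline r_{k-1}=(1+\theta h)r'-\underline r_{k-1}-\theta h\,(y-b_k)\cdot\nu+O(h^2).$$
Now use (5.5). Argue in the same way with the circumcentre, a farthest point and (5.6). We obtain
$$(1+\theta h)\underline r_k\ge\underline r_{k-1}+h\lambda_k+\theta h(1-2\delta),$$
$$(1+\theta h)\overline r_k\le\overline r_{k-1}+h\lambda_k+\theta h(1+2\delta).$$

The first inequality gives $\underline r_k\ge\min\{\underline r_{k-1},1-2\delta\}-h\lambda_k^-$. By (5.1), the condition $\underline r_k\ge r_0/2$ therefore persists. Subtracting the two inequalities eliminates $\lambda_k$:
$$\overline r_k-\underline r_k\le4\delta+R(1+\theta h)^{k_1-k}.$$
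For large $\theta$, the right side is at most $5\delta$ at $k_2=k_1+\lfloor1/h\rfloor$.

Move the origin to the circumcentre of $E_{k_2}$, and put $a_k=h\sum_{k_2<j\le k}\lambda_j$. The proof of (4.3) also applies to the outer and inner radii about this fixed origin. The outer inequality and the volume bound give a lower bound on $a_k$. The inner inequality then gives an upper bound. Hence, for some $\delta'=C(n,s)\delta$,
$$B_{1-\delta'}\subset E_k\subset B_{1+\delta'},\qquad|a_k|\le\delta'\qquad\text{for }k_2\le k\le k_2+\delta/h. \tag{5.7}$$

**Step 3: the sheets merge.** For $k$ as in (5.7), put $\alpha=s/(2n)$, $t_0=10^4\delta'$, and
$$\omega_k(t)=(0.999+a_k)t+t^{1+\alpha},\qquad\psi_k(t)=\operatorname{dist}\big((1-t)E_k,E_k^c\big).$$
By (5.7), $\psi_k(t)\ge t-2\delta'>\omega_k(t)$ on $[t_0,2t_0]$ if $\delta$ is small. So
$$\eta_k:=\max\{t\in[0,2t_0]:\psi_k(t)\le\omega_k(t)\}<t_0 .$$
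We claim that
$$\eta_k\le\big(\eta_{k-1}-ch\,t_0^{-s/2}\big)_+ . \tag{5.8}$$

Suppose $t=\eta_k>0$. Write $F=E_k$, $a=1-t$ and $\omega=\omega_k(t)=\psi_k(t)$. There are $x,y\in\partial F$ and a unit vector $\nu$ with $y=ax+\omega\nu$. The set $F$ has an interior ball of radius $\omega$ at $y$, and an exterior ball of radius $\omega/a$ at $x$.

The homothety $\Phi(z)=az+\omega\nu$ maps $F$ into $F$ and $x$ to $y$. With $D=F\setminus\Phi F$,
$$H_F(y)=a^{-s}H_F(x)-\Gamma,\qquad\Gamma:=2\int_DK(y-z)\,dz .$$

We first bound $\Gamma$ from below. Let $t'=1-a^2\in[\frac32t,2t]$. Then $\Phi^2(x)=a^2x+(t'/t)\omega\nu$, and
$$\omega_k(t')-(t'/t)\omega=t'(t'^\alpha-t^\alpha)\ge ct^{1+\alpha}.$$
Since $\psi_k(t')\ge\omega_k(t')$, the ball of radius $ct^{1+\alpha}$ about $\Phi^2(x)$ lies in $F$. The set $\Phi^2F$ has an exterior ball of radius $a\omega$ at $\Phi^2(x)$. So a fixed fraction of the first ball lies in $F\setminus\Phi^2F=D\cup\Phi D$.

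The map $\Phi$ moves points of $B_2$ by at most $Ct$. Hence $|D\cap B_{Ct}(y)|\ge ct^{n(1+\alpha)}$, and $\Gamma\ge ct^{-s/2}$.

Now apply (3.8) at $x$ and at $y$. Since $H_F(y)\le Ct^{-s}$, for small $t_0$ we get
$$d_{k-1}(y)-a\,d_{k-1}(x)=h\big[t\lambda_k-(1-a^{1+s})H_F(y)+a^{1+s}\Gamma\big]\ge h\big[t\lambda_k+ct^{-s/2}\big]. \tag{5.9}$$

For an upper bound, let $\tau=\max\{t,\eta_{k-1}\}$. The inequality $\psi_{k-1}(\tau)\ge\omega_{k-1}(\tau)$ implies
$$d_{k-1}((1-\tau)x)\le(1-\tau)d_{k-1}(x)-\omega_{k-1}(\tau).$$
Since $d_{k-1}$ is $1$-Lipschitz and $\omega_{k-1}$ is increasing,
$$d_{k-1}(y)-a\,d_{k-1}(x)\le\omega_k(t)-\omega_{k-1}(t)+C(\tau-t)=ht\lambda_k+C(\eta_{k-1}-\eta_k)_+ .$$
Compare this with (5.9). The multiplier cancels, and (5.8) follows.

For small $\delta$ we have $c\delta t_0^{-s/2}>2t_0$. So $\eta_k=0$ for some $k\le k_2+\delta/h$.

**Step 4: reflectivity.** For this $k$, and with $\varrho=0.998$, we have $(1-t)E_k+B_{\varrho t}\subset E_k$ for all small $t>0$. Composing these inclusions gives the same for all $t\in(0,1]$. Thus $E_k$ contains the convex hull of $\{x\}\cup B_\varrho$ for every $x\in E_k$.

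Let $x\in E_k$ and $y\notin E_k$, with $|x|>|y|$. By separation, there is a unit vector $\nu$ with $\nu\cdot y\ge\max\{\varrho,\nu\cdot x\}$. Let $y^\perp$ be the component of $y$ orthogonal to $\nu$. Then $|y^\perp|^2\le(1+\delta')^2-\varrho^2$, and
$$|x|^2-|y|^2=|x-y|^2+2y\cdot(x-y)\le|x-y|^2+2|y^\perp||x-y| .$$
By (5.7) we also have $|x|^2-|y|^2\le4\delta'$. Combining the two bounds,
$$\frac{|x|^2-|y|^2}{2|x-y|}\le\sqrt{\delta'}+\sqrt{(1+\delta')^2-\varrho^2}<\frac18$$
for small $\delta$. Hence $E_k$ is $(0,\frac18)$-reflective. ∎

## 6. Proofs of Theorems A and C

By Propositions 5.1 and 4.2, it suffices to reach $\mathcal E_k\le P_s(B)+\varepsilon_0$ within a controlled time. In particular, the second assertion of Theorem C holds for discrete flows.

Let $T_1$ be large. By (3.3), there is $1\le k\le T_1/h$ with
$$\int_{\partial E_k}V_k^2\le\frac{CM_0}{T_1}\le1 .$$
Put $f=\int_{\partial E_k}|V_k|$. Then
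$$f\le\big(CM_0P(E_k)/T_1\big)^{1/2}\le P(E_k)^{1/2}. \tag{6.1}$$
Testing (2.1) with a field equal to $x$ on $B_R$ gives $|\lambda_k|\le C(1+f)$, where $C$ may now depend on $M_0$.

If $s>1-\frac1n$, Proposition 2.1 gives
$$P(E_k)\le C(1+f)^\gamma\le C\big(1+P(E_k)\big)^{\gamma/2}.$$
Since $\gamma<2$, it follows that $P(E_k)\le A$, with $A$ independent of $h$ and $T_1$. For arbitrary $s$, Lemma 3.1 gives the same bound with $A=CM_0r_h^{s-1}$.

Let $\eta$ be given by Lemma 4.1 for $A$ and $\varepsilon_0$. By (6.1), we can choose $T_1$, depending on $A$, so that $f\le\min\{1,\eta\}$. Then $|\lambda_k|\le2C<r_h^{-s}$ for small $h$, so $|E_k|=m$ by Lemma 3.3. Lemma 4.1 now gives
$$\mathcal E_k=P_s(E_k)\le P_s(B)+\varepsilon_0 .$$
This proves all the statements about discrete flows.

Finally, suppose $T$ is independent of $h$, and take a sequence $h\to0$ defining a flat flow. The centres $b$ are bounded, so they converge along a subsequence. By the Arzelà–Ascoli theorem, (1.1) passes to the limit for $t>T$. ∎
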